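\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
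\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Entropy and drift in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed negatively curved manifold of dimension at least $3$ whose
fundamental group has walls, for instance a cubulated group or a real
hyperbolic lattice. We prove the singularity conjecture for $M$: for every
finitely supported admissible random walk on the fundamental group, the
fundamental inequality is strict for the Riemannian distance, and the exit
measure is singular with respect to the Patterson--Sullivan measure. No
symmetry, pinching or analyticity is required of the metric. We show that
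equality would force the span of the exponentiated Gromov product to be a normal
family, and we construct rapidly oscillating functions in this span from a Lie
algebra of formal symmetries of the geodesic flow.
\end{abstract}

\maketitle

\section{Main results}

Throughout this article, $M$ is a closed connected $C^\infty$ Riemannian
manifold of dimension $n\geq 3$ with negative sectional curvature, $X$ is its
universal cover and $\Gamma$ its fundamental group. We identify $\Gamma$ with
the orbit of a point $o\in X$, so that it inherits the Riemannian distance $d$,
and we write $|g|=d(e,g)$. The sphere at infinity $\partial X$ carries measures
of two different origins.
\begin{itemize}
\item The geometry provides the Patterson--Sullivan measure $\rho_\infty$, which
describes how large balls of $\Gamma$ are distributed at infinity. Let $v$ be
the exponential growth rate of these balls.
\item A finitely supported probability measure $\mu$ on $\Gamma$ which is
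\emph{admissible} (its support generates $\Gamma$ as a semigroup) provides the
law $\mu_\infty$ of the limit of the random walk. Let
$h(\mu)=\lim -\frac1k\sum_g\mu^{*k}(g)\log\mu^{*k}(g)$ be its entropy and
$\ell(\mu)=\lim\frac1k\sum_g\mu^{*k}(g)|g|$ its drift.
\end{itemize}
The fundamental inequality of Guivarc'h reads $h(\mu)\leq\ell(\mu)v$. Its
equality case is described by the following theorem, proved in~\cite{BHM} for
symmetric measures and in~\cite{GT} in general. We denote by
$G(x,y)=\sum_k\mu^{*k}(x^{-1}y)$ the Green function.

\begin{thm}\label{thm:known}
For a finitely supported admissible measure $\mu$, the following conditions are
equivalent: $h(\mu)=\ell(\mu)v$; the measures $\mu_\infty$ and $\rho_\infty$ are
equivalent; the function $G(x,y)e^{vd(x,y)}$ is bounded away from $0$ and
$\infty$.
\end{thm}

Both measures are quasi-invariant and ergodic, so they are mutually singular
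when these conditions fail.

When $d$ is replaced by a word distance, Gou\"ezel, Math\'eus and
Maucourant~\cite{GMM} showed that equality never occurs in a hyperbolic group
that is not virtually free. Their proof rests on the rationality of translation
lengths, which has no Riemannian counterpart, and they single out the case
$X=\HH^n$ as an open problem. This is an instance of the singularity conjecture,
see~\cite{KL}. We settle the problem for an arbitrary negatively curved metric,
under an assumption that involves only the abstract group $\Gamma$. It is a
variant of the measured wall structures of~\cite{RS}.

\begin{definition}\label{def:walls}
The group $\Gamma$ \emph{has walls} if there is a Borel measure $\varpi$ on the
space of subsets $A\subset\Gamma$, invariant under left translations, such that:
\begin{enumerate}
\item For all $x,y\in\Gamma$, one has $\varpi\{A: x\in A,\ y\notin A\}<\infty$.
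\item There are open subsets $O,O'$ of $\Gamma\cup\partial X$, both meeting
$\partial X$, for which
$\Omega=\{A: O\cap\Gamma\subset A,\ O'\cap A=\emptyset\}$ has positive measure.
\end{enumerate}
\end{definition}

\begin{ex}
A cocompact lattice of $\HH^n$ has walls: take the orbit points in a half-space,
with the invariant measure on half-spaces.

So does a group with a quasi-convex subgroup $H$ of codimension one. In this
case there is an $H$-invariant set $A$ whose boundary lies within bounded
distance of $H$, while neither $A$ nor its complement does. The shadow, seen
from $H$, of a point far from $H$ is contained in $A$ or disjoint from it. One
can therefore take $\varpi=\sum_{g\in\Gamma/H}\delta_{gA}$. This covers all
cubulated groups, in particular the groups of the Gromov--Thurston
manifolds~\cite{Gir} and of Ontaneda's Riemannian
hyperbolizations~\cite{Ont,LR}.
\end{ex}

Here is our main theorem.

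\begin{thm}\label{thm:main}
Let $M$ be a closed negatively curved manifold of dimension at least $3$ whose
fundamental group has walls. Every finitely supported admissible probability
measure $\mu$ on $\Gamma$ satisfies
\[
h(\mu)<\ell(\mu)v
\]
for the Riemannian distance. In particular, $\mu_\infty$ is singular with
respect to $\rho_\infty$.
\end{thm}

The measure $\mu$ need not be symmetric. The theorem applies to every negatively
curved metric on the manifolds of the above examples. By geometrization, this
includes all closed negatively curved $3$-manifolds.

\begin{rmk}
The closest earlier results are the following.
\begin{enumerate}
\item In the presence of cusps, singularity goes back to Guivarc'h and
Le~Jan~\cite{GL}. See~\cite{GT} for variable curvature.
\item For cocompact Fuchsian groups, it was recently proved by Kosenko and
Tiozzo~\cite{KT} and by B\'enard~\cite{Ben}.
\item Bogachev~\cite{Bog} extended this to lattices of higher dimensional real
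hyperbolic spaces, among them all cocompact Kleinian groups.
\end{enumerate}
In (2) and (3) the curvature is constant, so that the boundary is homogeneous
and the Gromov product is given by a formula. For a general metric, the boundary
has no invariant smooth structure and the Gromov product is only known to be
H\"older continuous. Most of this article is devoted to this difficulty.
\end{rmk}

Theorem~\ref{thm:main} follows from two statements about the kernel
\[
\Theta(\xi,\eta)=e^{2v(\xi|\eta)},\qquad \xi\neq\eta\in\partial X,
\]
where $(\cdot|\cdot)$ is the Gromov product based at $o$. A \emph{configuration}
$(U,C,B)$ consists of a nonempty open set $U\subset\partial X$, a compact set
$C$ disjoint from $\overline U$, and a compact set $B\subset C$ with nonempty
interior in $\partial X$. Let $\cH(U,C)$ be the closed complex linear span of
the functions $\Theta(\xi,\cdot)$, $\xi\in U$, for the uniform norm on $C$.

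The first statement is probabilistic. It is a form of Montel's theorem.

\begin{thm}\label{thm:compact}
Assume that $\Gamma$ has walls and that $h(\mu)=\ell(\mu)v$ for some finitely
supported admissible $\mu$. There is a configuration such that the restriction
operator $\cH(U,C)\to L^2(B,\sigma)$ is compact for every finite measure
$\sigma$ on $B$.
\end{thm}

The second statement is geometric, and does not require walls.

\begin{thm}\label{thm:noncompact}
For every $M$ and every configuration, there is a finite measure $\sigma$ on $B$
such that the restriction operator $\cH(U,C)\to L^2(B,\sigma)$ is not compact.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} from these two statements]
If $h(\mu)=\ell(\mu)v$, the configuration given by Theorem~\ref{thm:compact}
contradicts Theorem~\ref{thm:noncompact}. Singularity then follows from
Theorem~\ref{thm:known}.
\end{proof}

Let us describe the two proofs and the ideas they borrow.
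\begin{itemize}
\item In the equality case, $\Theta$ is the Na\"im kernel of the walk. As the
jumps are bounded, this kernel factors through the points of $\Gamma$ that lie
along a wall. The factorization, and the idea of using it in a dimension count,
come from~\cite{KT}. We replace their Fourier analysis by mass
transport~\cite{BLPS}.
\item Although $\Theta(\xi,\eta)$ need not be differentiable in $\xi$, we can
differentiate it along any Hamiltonian that preserves the polynomial relations
between the jets of the stable leaves. The Hamiltonians that do so for both
families of leaves form a Lie algebra. If it is infinite dimensional or has a
nontrivial abelian ideal, the derivatives include oscillating functions.
Otherwise, we prove that $M$ is locally symmetric. Relations between jets of
leaves, formal symmetries, the theory of Cartan and Guillemin, and sampling along
leaves all appear in OpenAI's proof of Katok's entropy conjecture~\cite{OAI}.
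That work assumes that the Liouville measure has maximal entropy. We have no
such assumption, and we use none of its results.
\end{itemize}

Some natural questions are not answered here. We do not treat groups without
walls, such as Kazhdan groups, and we do not compare $\mu_\infty$ with the
visual measures. Nor do we prove the conjecture of Sullivan on Brownian motion
recalled in~\cite{GMM} (see~\cite{Fox} for a recent account):
Theorem~\ref{thm:compact} uses that the state space is discrete.

Section~\ref{sec:compact} contains the proof of Theorem~\ref{thm:compact}. The
Lie algebra is constructed in Section~\ref{sec:formal}.
Sections~\ref{sec:osc} and~\ref{sec:finite} deal with the two cases of
Theorem~\ref{thm:noncompact}.

\section{Compactness in the equality case}\label{sec:compact}

In this section we prove Theorem~\ref{thm:compact}. By Theorem~\ref{thm:known},
we have
\begin{equation}\label{eq:green}
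G(x,y)\asymp e^{-vd(x,y)}.
\end{equation}

\subsection{The Na\"im kernel}

By~\cite{Anc,INO}, the limits
\[
K(g,\eta)=\lim_{z\to\eta}\frac{G(g,z)}{G(e,z)},\quad
\check K(g,\xi)=\lim_{x\to\xi}\frac{G(x,g)}{G(x,e)},\quad
\Theta_\mu(\xi,\eta)=\lim_{\substack{x\to\xi\\ z\to\eta}}
\frac{G(x,z)}{G(x,e)G(e,z)}
\]
exist and are positive and continuous, for $\xi\neq\eta$ in $\partial X$. The
first two are the densities of the translates by $g$ of $\mu_\infty$ and of the
exit measure $\check\mu_\infty$ of the reflected walk. From the definitions,
\begin{equation}\label{eq:cocycle}
K(y,g\eta)K(g^{-1},\eta)=K(g^{-1}y,\eta),
\end{equation}
and the measure $\Theta_\mu\,\check\mu_\infty\otimes\mu_\infty$ is
$\Gamma$-invariant.

\begin{lem}\label{lem:naim}
For any configuration, the quotient $\Theta_\mu/\Theta$ is, on $U\times C$, the
product of a positive function of $\xi$ and a positive continuous function of
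$\eta$.
\end{lem}
\begin{proof}
By~\eqref{eq:green}, both $\mu_\infty$ and $\check\mu_\infty$ are
quasi-conformal of dimension $v$, hence equivalent to $\rho_\infty$
by~\cite{Coo}. The Bowen--Margulis current
$\Theta\,\rho_\infty\otimes\rho_\infty$ is invariant and ergodic, so it is
proportional to $\Theta_\mu\,\check\mu_\infty\otimes\mu_\infty$. Thus
$q=\Theta_\mu/\Theta$ satisfies
$q(\xi,\eta)q(\xi',\eta')=q(\xi,\eta')q(\xi',\eta)$ almost everywhere, and by
continuity wherever both sides are defined.
\end{proof}

It is therefore enough to prove Theorem~\ref{thm:compact} for the closed span
$\cH_\mu$ of the functions $\Theta_\mu(\xi,\cdot)$, $\xi\in U$.

\subsection{Factorization through a wall}

Let $O,O',\Omega$ be as in Definition~\ref{def:walls}. The sets $O$ and $O'$ are
disjoint, since $\Gamma$ is dense in its compactification. Let
$C=\partial X\setminus O'$, and complete it to a configuration with
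$\overline U\subset O'$ and $B\subset O$. Fix a finite measure $\sigma$ on $B$.

For $A\subset\Gamma$, let $\Gamma_A=\{g:g^{-1}A\in\Omega\}$. Let $\partial A$ be
the set of endpoints of the steps of the walk that enter or leave $A$. As $\mu$
is finitely supported, $\varpi\{A:e\in\partial A\}$ is finite.

The Gromov product of a point of $B$ and a point outside $O$ is bounded. If
$g\in\Gamma_A$, the complement of $g^{-1}A$ lies outside $O$. Hence,
by~\eqref{eq:green},
\begin{equation}\label{eq:decay}
K(g^{-1}y,\eta)\lesssim e^{-vd(g,y)}
\end{equation}
for $g\in\Gamma_A$, $\eta\in B$, and $y$ within bounded distance of
$\Gamma\setminus A$. The right hand side is comparable to $G(g,y)$, which
defines a bounded operator on $\ell^2(\Gamma)$ by nonamenability. We obtain a
bounded operator
\[
T_A:\ell^2(\partial A)\to\ell^2\bigl(\Gamma_A;L^2(B,\sigma)\bigr),\qquad
(T_Ac)_g(\eta)=\sum_{y\in\partial A}c_yK(g^{-1}y,\eta).
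\]

Assume now that $A\in\Omega$. For $g\in\Gamma_A$, the sets $gO$ and $O'$ are
disjoint, so $gB\subset C$. For a continuous function $u$ on $C$, set
\[
(J_Au)_g(\eta)=u(g\eta)K(g^{-1},\eta).
\]
By~\eqref{eq:decay} with $y=e$ and the convergence of $\sum e^{-2v|g|}$, the
operator $J_A$ is bounded with values in $\ell^2(\Gamma_A;L^2(B,\sigma))$.
Moreover $(J_Au)_e=u|_B$.

\begin{lem}\label{lem:factor}
For $A\in\Omega$, the space $J_A\cH_\mu$ lies in the closure of the range of
$T_A$.
\end{lem}
\begin{proof}
Let $P(y',y)=\mu(y'^{-1}y)$. Since $GP=PG=G-\mathrm{Id}$, we have
$G(P1_A-1_AP)G=G1_A-1_AG$. For $x\notin A$ and $z\in A$, this reads
\[
G(x,z)=\sum_{y',y\in\partial A}G(x,y')P(y',y)\bigl(1_A(y)-1_A(y')\bigr)G(y,z).
\]
Divide by $G(x,e)G(e,z)$, and let $x\to\xi\in U$ and $z\to g\eta$, where
$g\in\Gamma_A$ and $\eta\in B$. As in~\eqref{eq:decay}, we eventually have
$G(x,y')/G(x,e)\lesssim e^{-v|y'|}$ and $G(y,z)/G(e,z)\lesssim_g e^{-v|y|}$ on
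$\partial A$. Dominated convergence gives
$\Theta_\mu(\xi,g\eta)=\sum_yc_y(\xi)K(y,g\eta)$, where
$|c_y(\xi)|\lesssim e^{-v|y|}$ and $c_y(\xi)$ does not depend on $g$ or $\eta$.
By~\eqref{eq:cocycle}, $J_A\Theta_\mu(\xi,\cdot)=T_Ac(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $V_A$ be the partial isometry in the polar decomposition of $T_A$. Put
$f(A,y,g)=\|(V_A\delta_y)_g\|^2$ if $y\in\partial A$ and $g\in\Gamma_A$, and
$f=0$ otherwise. This function is measurable and invariant under the diagonal
action of $\Gamma$, and $\sum_gf(A,y,g)\leq1$. Therefore
\[
\int\sum_yf(A,y,e)\,d\varpi(A)=\int\sum_gf(A,e,g)\,d\varpi(A)
\leq\varpi\{A:e\in\partial A\}<\infty.
\]
Hence, for some $A\in\Omega$, the operator $c\mapsto(V_Ac)_e$ is
Hilbert--Schmidt. For $u\in\cH_\mu$, Lemma~\ref{lem:factor} gives
$u|_B=(V_AV_A^*J_Au)_e$. This is a compact operator applied to $u$.
\end{proof}

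\section{Formal symmetries of the geodesic flow}\label{sec:formal}

Random walks play no further role, and the letter $h$ now denotes a Hamiltonian.

\subsection{The space of geodesics}

Let $m=n-1$, let $g_t$ be the geodesic flow on the unit tangent bundle $SX$, and
let $N$ be its orbit space. This is a manifold of dimension $2m$ with the
homotopy type of the sphere $S^m$. The contact form is a connection on the
$\R$-bundle $SX\to N$. Its curvature is a $\Gamma$-invariant exact symplectic
form $\omega$. We write $x=(\xi,\eta)\in N$ for the geodesic from $\eta$ to
$\xi$. The stable leaf $L^+_x=L^+_\xi$ consists of the geodesics ending at
$\xi$, and is identified with $\partial X\setminus\{\xi\}$. The unstable leaf
$L_x^-$ consists of those starting at $\eta$. These leaves are smooth transverse
Lagrangian submanifolds, with tangent spaces $E_x^\pm$. Their horizontal lifts
are the strong stable and unstable leaves. Consequently (see~\cite{Ota}), a
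suitably oriented quadrilateral with sides in
$L_\xi^+,L_\eta^-,L^+_{\xi'},L^-_{\eta'}$ has symplectic area
\begin{equation}\label{eq:area}
2\bigl[(\xi'|\eta')+(\xi|\eta)-(\xi|\eta')-(\xi'|\eta)\bigr].
\end{equation}

Given $w\in SX$ above $x$, the exponential of the contact plane at $g_tw$, for
the Sasaki metric, is a chart of $N$ around $x$. We call it the \emph{chart at
time $t$}, and we write $\|\cdot\|_t$ for the norm of a jet in this chart. The
\emph{plaques at time $t$} are the pieces of $L^\pm_x$ of a fixed small size in
this chart. We use the following standard properties of Anosov flows. Plaques
have uniformly bounded derivatives of every order, and they vary H\"older
continuously in the $C^1$ topology. There are $\theta<1$ and $c>0$ such that,
for $s\leq t$, the stable plaque at time $s$ has diameter $O(\theta^{t-s})$ in
the chart at time $t$. Within distance of order $e^{-c(t-s)}$ of this plaque,
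the derivatives of order $k$ of the change of charts and of its inverse are
$O_k(e^{ck(t-s)})$. The unstable plaques behave in the same way when time is
reversed. Finally, both foliations are absolutely continuous. ``Almost every''
always refers to the Liouville measure.

\subsection{Homogeneous coordinates}

Let $\cO_x$ be the algebra of real Taylor series at $x$. It is a Lie algebra for
the Poisson bracket, and we write $X_h=\{h,\cdot\}$. An element $\phi\in\cO_x$
is \emph{homogeneous of weight $\lambda$} if, for every $k$,
\[
\|j^k_x\phi\|_t\leq e^{\lambda t+o(|t|)}\qquad\text{as }t\to\pm\infty.
\]
Weights add under products and under Poisson brackets. We apply Oseledets'
theorem to the jets of each order. The projections between jet spaces map the
Oseledets spaces onto each other. Hence almost every $x$ has formal coordinates
$a_1,\dots,a_m,b_1,\dots,b_m$ of weights $\chi_1,\dots,\chi_m$,
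$-\chi_1,\dots,-\chi_m$, with $\chi_i>0$. The rescaled coordinates
\[
z^t=(e^{-t\chi_i}a_i,\ e^{t\chi_i}b_i)_{1\leq i\leq m}
\]
and their inverse have jets of size $e^{o(|t|)}$ at $x$ in the chart at time
$t$. We only consider such points $x$.

Every element of $\cO_x$ is the sum of its homogeneous components. The
derivation that multiplies the component of weight $\lambda$ by $\lambda$
preserves the Poisson bracket. It is therefore of the form $X_{\mathbf e_x}$,
where $\mathbf e_x\in\cO_x$ has weight $0$ and vanishes at $x$. A closed
subspace of $\cO_x$ that is invariant under $X_{\mathbf e_x}$ is \emph{graded}:
it contains the components of its elements.

The infinite jet along $L^+=L_x^+$ of a smooth function is called
\emph{moderate} if there is $\lambda$ such that, for each $k$, its $k$-jet is at
most $e^{\lambda t+o(t)}$ on the stable plaque at time $t$, in the chart at time
$t$, as $t\to+\infty$. Moderate jets form a Poisson algebra $\cO(L^+)$ which
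depends only on the leaf. We define $\cO(L^-)$ by reversing time. The next lemma
is a version of the theory of nonstationary normal forms, see~\cite{KS}.

\begin{lem}\label{lem:extend}
Taking the Taylor series at $x$ identifies $\cO(L^+)$ with the elements of
$\cO_x$ whose weights are bounded above, and $\cO(L^-)$ with those whose weights
are bounded below. In the first case one can take for $\lambda$ any upper bound
of the weights.
\end{lem}
\begin{proof}
The Taylor series of a moderate jet has weights at most $\lambda$. Conversely,
let $\phi\in\cO_x$ have weights at most $\lambda$. For an integer $t$, let
$\phi_t$ be its Taylor polynomial of degree $K$ in the chart at time $t$. The
difference $\phi_{t+1}-\phi_t$ vanishes to order $K$ at $x$, and its derivatives
in this chart are at most $e^{\lambda t+o(t)}$. On the stable plaque at time
$s\leq t$, we get
\[
\|j^k(\phi_{t+1}-\phi_t)\|_s\lesssim
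e^{\lambda t+o(t)}\,\theta^{(K-k)(t-s)}\,e^{ck(t-s)}.
\]
If $K$ is large in terms of $k$ and $\lambda$, the sum over $t\geq s$ is at most
$e^{\lambda s+o(s)}$. Thus $j^k\phi_t$ converges along $L^+$, with the required
bound. The same estimate shows that the limit does not depend on $K$, and that a
moderate jet whose Taylor series at $x$ vanishes is zero.
\end{proof}

In particular, $a$ and $b$ extend along both leaves. A function of negative
weight vanishes on $L^+$, so $b=0$ there. The bounds on $z^t$ show that it is a
system of coordinates along a ball of radius $e^{-o(t)}$ in the stable plaque at
time $t$, whose image contains a ball of radius $e^{-o(t)}$. Letting
$t\to\infty$, we see that $a:L^+\to\R^m$ is a diffeomorphism and that $(a,b)$
are coordinates all along $L^+$. A moderate jet along $L^+$ is a power series in
$b$ whose coefficients are polynomials in $a$. Indeed, the monomials that occur
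in its Taylor series at $x$ have bounded degree in $a$ for each degree in $b$,
and the estimate in the above proof propagates this expansion along the leaf.
The symmetric statements hold along $L^-$.

We extend $(a,b)$ to smooth coordinates on a neighborhood of $L^+=L^+_\xi$. Let
$\delta$ denote a visual distance from $\xi'$ to $\xi$.

\begin{lem}\label{lem:taylor}
There is $\kappa>0$ with the following property. Over any closed ball of
$L^+\simeq\R^m$, and for $\xi'$ close to $\xi$, the leaf $L^+_{\xi'}$ is a graph
$b=F(a)$ with $\partial^\alpha F=O_\alpha(\delta^{\kappa(1+|\alpha|)})$ for all
$\alpha$.
\end{lem}
\begin{proof}
Take $t=\epsilon\log(1/\delta)$ with $\epsilon$ small, and work in the chart at
time $t$. Along the ball, $z^t$ and its inverse have jets of size $e^{o(t)}$.
Within distance $e^{-c't}$ of the ball, the derivatives of order $k$ of $z^t$
are $O_k(e^{c'(k+1)t})$, for some constant $c'$. If $\epsilon$ is small, the
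relevant piece of $L^+_{\xi'}$ is within $e^{-(c'+1)t}$ of $L^+$ in the $C^1$
sense. Taylor's formula at a high order then shows that the jets of $z^t$ and of
its inverse are still $e^{o(t)}$ along this piece. So the piece is a graph in the
coordinates $z^t$, of a function $F^t$ whose derivatives are $e^{o(t)}$. It
remains to note that $F(a)=e^{-t\chi}F^t(e^{-t\chi}a)$, where
$\chi=\mathrm{diag}(\chi_i)$.
\end{proof}

\subsection{Relations between the jets of the leaves}

At a point of $L^-$, an $m$-dimensional submanifold transverse to $L^-$ has a
formal equation $b=\sum F_\alpha a^\alpha/\alpha!$. Let $\cA^+$ be the algebra
of polynomials in the components of the $F_\alpha$. We give the weight
$-\chi_i-\alpha\cdot\chi$ to the $i$-th component of $F_\alpha$. Only finitely
many monomials have weight larger than a given number. Let $\widehat\cA^+$ be
the product of the weight spaces, and let
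\[
I^+=\{P\in\cA^+: P\text{ vanishes on the jet at $y$ of $L^+_y$, for all }
y\in L^-\}.
\]
The homogeneous coordinates at two points of $L^-$ are polynomial functions of
each other at each transverse order. Hence $\cA^+$ and $I^+$, as sets of
functions of jets, depend only on $L^-$. Their grading depends on $x$, but not
on the choice of homogeneous coordinates at $x$. Exchanging $a$ and $b$, we get
$I^-\subset\cA^-$, which depend only on $L^+$.

We also need a description of $I^+$ in terms of $L^+$. A \emph{functional} is a
function $\Phi(F)$ of a small smooth graph $F$ over some closed ball of $L^+$
such that, for each $k$, there is $r$ for which $\Phi$ is $C^k$ near $0$ for the
$C^r$ norm. Since the ball may be enlarged, this notion does not depend on the
coordinates. Substituting $F=\sum F_\alpha a^\alpha/\alpha!$ in the Taylor
series of $\Phi$ at $0$, we obtain $\widehat\Phi\in\widehat\cA^+$. By
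Lemma~\ref{lem:taylor}, for every $T$, all sufficiently long truncations of
$\widehat\Phi$ agree with $\Phi$ on the leaves $L^+_{\xi'}$ up to $O(\delta^T)$.
Here the coordinates along $L^-$ and those near $L^+$ can be used
interchangeably, as they agree to infinite order at $x$. We say that $\Phi$ is
\emph{negligible} if $\Phi(L^+_{\xi'})=O(\delta^T)$ for all $T$.

\begin{lem}\label{lem:relations}
For almost every $x$, a functional $\Phi$ is negligible if and only if all the
homogeneous components of $\widehat\Phi$ belong to $I^+$. In particular, $I^+$
is graded.
\end{lem}
\begin{proof}
The condition is clearly sufficient. For the converse, write $P(y)$ for the
value of $P\in\cA^+$ on the jet of $L_y^+$. For integers $K,T$, let $J_x$ be the
space of those $P$, with weights at least $-K$, such that
$P(y)=O(\dist(x,y)^T)$ as $y\to x$ in $L^-$.

A polynomial with weights at least $-K$ is a function on a finite dimensional
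manifold of jets, and it is determined by its own jet of a fixed order at the
point given by $L_x^+$. In this way $J$ is a measurable invariant subbundle of a
continuous linear cocycle over $SM$. The bounds on $z^t$ show that a polynomial
of weight $\lambda$ lies in the Oseledets space of exponent $\lambda$. Applying
Oseledets' theorem to $J$, we find that $J_x$ is graded almost everywhere.

Let $P\in J_x$ have weight $-\lambda$, and fix $y\in L^-$. By Poincar\'e
recurrence, there are arbitrarily large times $t$ for which the estimate
defining $J_x$ holds on the unstable plaque at time $-t$, with a constant
bounded by a fixed multiple of $\|P\|_{-t}$. This gives
$|P(y)|\leq e^{\lambda t+o(t)}\theta^{Tt}$. Hence $P\in I^+$ as soon as
$e^\lambda\theta^T<1$.

If $\Phi$ is negligible and $\lambda$ is given, choose such a $T$. A long
truncation of $\widehat\Phi$ lies in $J_x$. Its component of weight $-\lambda$
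then lies in $J_x$, and therefore in $I^+$.
\end{proof}

We fix a set of full measure in $N$, invariant under $\Gamma$ and under the
reversal of geodesics, on which the above statements hold for both signs. Its
points are called \emph{typical}. By absolute continuity, we may assume that
almost every point of each leaf through a typical point is typical.

\subsection{The Lie algebra}

A Hamiltonian flow moves submanifolds, so we can differentiate a function of a
submanifold along $X_h$. We denote this operation by $D_h$. On graphs, it is
the derivative in the direction
\[
a\mapsto\bigl(\{h,b\}-DF\cdot\{h,a\}\bigr)(a,F(a)).
\]
If $h\in\cO_x$ has weight $\lambda$, then $D_h$ is a derivation of $\cA^+$ and
of $\cA^-$ that adds $\lambda$ to the weights. If $h\in\cO(L^+)$, then $D_h$
acts on $\cA^-$, and continuously on $\widehat\cA^+$. After a smooth
representative of $h$ is chosen, it also acts on functionals, and
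$\widehat{D_h\Phi}=D_h\widehat\Phi$ by the chain rule.

\begin{definition}
For a typical point $x$, let $\fg_x$ be the set of $h\in\cO_x$ all of whose
homogeneous components $h_\lambda$ satisfy $D_{h_\lambda}I^+\subset I^+$ and
$D_{h_\lambda}I^-\subset I^-$.
\end{definition}

\begin{prop}\label{prop:algebra}
Let $x$ be typical.
\begin{enumerate}
\item The set $\fg_x$ is a closed Lie subalgebra of $\cO_x$. It contains $1$ and
$\mathbf e_x$, so its closed ideals are graded.
\item The algebra $\fg(L^\pm)=\fg_x\cap\cO(L^\pm)$ is the same for all typical
points of $L^\pm$.
\item The elements of negative weight of $\fg_x$ generate a group that acts
transitively on $L^+$, and those of positive weight do the same on $L^-$. In
particular $\fg_x$ is \emph{transitive}: the vectors $X_h(x)$, $h\in\fg_x$, span
$T_xN$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For fixed $\lambda$ and $P$, the polynomial $D_{h_\lambda}P$ depends on a
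finite jet of $h$. So $\fg_x$ is closed. It is a Lie algebra because
$[D_h,D_{h'}]=\pm D_{\{h,h'\}}$. It contains $\mathbf e_x$ because $I^\pm$ are
graded.

(2) Let $h\in\cO(L^+)$. As $I^-$ is graded, the components of $h$ preserve it if
and only if $D_h$ does. By Lemma~\ref{lem:relations}, they preserve $I^+$ if and
only if $D_h$ maps negligible functionals to negligible functionals. Neither
condition refers to $x$. The case of $L^-$ is symmetric.

(3) An element of negative weight vanishes on the Lagrangian submanifold $L^+$.
Its vector field is thus tangent to $L^+$, and lowers the weight in $\R[a]$.
These fields generate a group $\mathcal U$ that acts unipotently on the
polynomials of weight at most $\max\chi_i$. The leaf $L^+$ embeds in the dual of
this space. Orbits of connected unipotent linear groups are closed, so
$\mathcal Ux$ is a closed submanifold of $L^+$.

Consider the restrictions to $L^+$ of the fields $X_h$, where $h\in\fg(L^+)$ is
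constant on $L^+$. They form a $\mathcal U$-invariant Lie algebra of polynomial
fields. The components of $h$ of nonnegative weight give fields that vanish at
$x$. Hence all these fields are tangent to $\mathcal Ux$ at $x$, and then
everywhere on $\mathcal Ux$. By (2), this applies to $h=\mathbf e_y$ for any
typical $y\in L^+$. The backward flow of this field contracts $L^+$ to $y$, so
$y\in\mathcal Ux$. Typical points are dense, whence $\mathcal Ux=L^+$.
\end{proof}

\subsection{Derivatives of the kernel}

Let $(U,C,B)$ be a configuration, and let $x=(\xi,\eta_0)$ be typical with
$\xi\in U$. Let $\cW$ be the space of continuous complex functions $u$ on
$L^+=\partial X\setminus\{\xi\}$ such that $\Theta(\xi,\cdot)u$, restricted to
$C$, belongs to $\cH(U,C)$. It is closed under locally uniform limits.

\begin{lem}\label{lem:derivatives}
The space $\cW$ contains the restrictions to $L^+$ of the following functions:
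\begin{enumerate}
\item the elements of $\fg(L^+)\otimes\C$;
\item the products $hh'$, where $h$ and $h'$ belong to two commuting ideals of
$\fg(L^+)\otimes\C$;
\item the powers $h^k$, where $h$ belongs to an abelian ideal of this algebra.
\end{enumerate}
\end{lem}
\begin{proof}
For $y=(\xi,\eta)\in L^+$ and a small graph $L'$, let $y(L')=L'\cap L_y^-$. Let
$\beta_y(L')$ be the symplectic area of the thin strip bounded by
$L^+,L_y^-,L',L_x^-$ along a path from $x$ to $y$ that depends continuously on
$y$. Then $k_y=\exp(v\beta_y)$ is a functional, with bounds that are locally
uniform in $y$. By~\eqref{eq:area},
\begin{equation}\label{eq:ky}
k_y(L^+_{\xi'})=
\frac{\Theta(\xi',\eta)\Theta(\xi,\eta_0)}{\Theta(\xi,\eta)\Theta(\xi',\eta_0)}.
\end{equation}
Define $\widetilde D_h\Phi(L')=D_h\Phi(L')+v\,h(x(L'))\Phi(L')$. For
$h_1,\dots,h_k\in\fg(L^+)\otimes\C$, put
\[
\tau(h_1,\dots,h_k)(y)=(\widetilde D_{h_1}\cdots\widetilde D_{h_k}k_y)(L^+).
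\]
This function belongs to $\cW$. Indeed, let $\nu$ be a real measure on $C$ that
annihilates $\cH(U,C)$. By~\eqref{eq:ky}, the functional
$\int k_{(\xi,\eta)}\Theta(\xi,\eta)\,d\nu(\eta)$ is negligible. The operators
$\widetilde D_{h_i}$ preserve this property, and a negligible functional
vanishes at $L^+$. So $\nu$ annihilates $\Theta(\xi,\cdot)\tau(h_1,\dots,h_k)$,
and the Hahn--Banach theorem applies.

To compute $\tau$, we only need Lagrangian graphs. On them, Stokes' formula
gives $D_h\beta_y(L')=h(y(L'))-h(x(L'))$, for the appropriate choice of the sign
of the Poisson bracket. Therefore
\begin{equation}\label{eq:first}
\widetilde D_hk_y(L')=v\,h(y(L'))\,k_y(L').
\end{equation}
In particular $\tau(h)=vh$, which proves (1). On Lagrangian graphs we also have
$[\widetilde D_h,\widetilde D_{h'}]=\pm\widetilde D_{\{h,h'\}}$. To see this,
lift $L'$ horizontally to $SX$, and let $s$ be the height of the lift above a
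fixed horizontal lift of $L^-_x$, suitably oriented. Then $\widetilde D_h$ is
the action of the contact lift of $X_h$ on the function $e^{vs}\Phi(L')$.

Let $J,J'$ be commuting ideals, with $h_1,\dots,h_k\in J$ and $h'\in J'$. We
claim that
\begin{equation}\label{eq:product}
\tau(h',h_1,\dots,h_k)=v\,h'\,\tau(h_1,\dots,h_k).
\end{equation}
This gives (2) and (3). By continuity, it is enough to check the claim at a
typical point $y$. By Proposition~\ref{prop:algebra}, $\fg(L^+)$ is dense in
$\fg_y$. So the centralizer of $J$ in $\fg_y\otimes\C$ is a closed ideal, and it
is graded. Write $h'=h'(y)+h_++h_-$, where $h_-$ is the sum of the components of
positive weight at $y$. Both $h_\pm$ are moderate along $L^+$ and commute with
$J$. The function $h_+$ vanishes on $L^+$, so
$(\widetilde D_{h_+}\Phi)(L^+)=0$ for every $\Phi$. The function $h_-$ vanishes
on $L^-_y$ to infinite order at $y$. At the level of Taylor series, the operator
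$\widetilde D_{h_-}$ thus commutes with the $\widetilde D_{h_i}$ and kills
$k_y$, by~\eqref{eq:first}. Only the constant $h'(y)$ contributes, which
proves~\eqref{eq:product}.
\end{proof}

\section{Construction of oscillating functions}\label{sec:osc}

The goal of this section is the following case of Theorem~\ref{thm:noncompact}.

\begin{prop}\label{prop:osc}
Assume that, for some typical $x$, the algebra $\fg_x$ is infinite dimensional
or has an abelian ideal containing a nonconstant function. Then the conclusion
of Theorem~\ref{thm:noncompact} holds.
\end{prop}

We need the structure theory of Cartan and Guillemin, see~\cite{Gui}
and~\cite[Section~6]{BDK}. We write $W_k,S_k,H_k,K_k$ for the simple Lie
algebras of all, divergence free, Hamiltonian and contact formal vector fields
in $k$ complex variables.

\begin{thm}\label{thm:CG}
Let $\fL$ be a closed transitive Lie algebra of complex formal vector fields.
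Every decreasing sequence of closed ideals of $\fL$ is stationary. A nonabelian
minimal closed ideal is topologically isomorphic to
$\C[[t_1,\dots,t_r]]\widehat\otimes\fS$, where $r\geq0$ and $\fS$ is either
finite dimensional and simple, or one of $W_k,S_k,H_k,K_k$. Its continuous
derivations are the elements of
$W_r\otimes1+\C[[t_1,\dots,t_r]]\widehat\otimes\Der\fS$. Here $\Der\fS=\fS$,
except for $S_k$ and $H_k$, where the Euler field has to be added.
\end{thm}

\begin{lem}\label{lem:family}
Assume that $\fg_x$ is infinite dimensional and that its abelian ideals consist
of constants. There are a closed ideal $J$ of $\fg_x\otimes\C$ and homogeneous
elements $p,c_0,\dots,c_k$ of $\cO_x\otimes\C$, with $dp(x)\neq0$ and
$c_0(x)\neq0$, such that
\begin{equation}\label{eq:family}
u_\phi=\sum_{j=0}^kc_j\,\phi^{(j)}(p)\in J
\quad\text{for every polynomial }\phi.
\end{equation}
Moreover, either $p$ is real, or $J$ commutes with its complex conjugate.
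\end{lem}

\begin{proof}
\emph{Step 1: a minimal ideal.} We view $\fL=(\fg_x\otimes\C)/\C$ as a Lie
algebra of vector fields. Let $I$ be minimal among its infinite dimensional
closed ideals, and let $J$ be the preimage of $I$ in $\fg_x\otimes\C$.

We first observe that $J$ commutes with any ideal $J'$ that is finite
dimensional or satisfies $\{J,J'\}\subset\C$. Indeed, the centralizer of $J'$ in
$J$ is a closed ideal of $\fg_x\otimes\C$ of finite codimension in $J$. In the
second case, this is because it contains all $h\in J$ with $dh(x)=0$.

A closed ideal of $\fL$ properly contained in $I$ is finite dimensional. By the
observation, its preimage $J'$ commutes with $J'$ and with $\overline{J'}$. Then
$J'+\overline{J'}$ is an abelian ideal defined over $\R$, so $J'=\C$. Thus $I$
is a minimal closed ideal. If $I\neq\overline I$, then $I\cap\overline I=0$, and
$J$ commutes with $\overline J$ by the observation. If $I$ were abelian, then so
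would be $J$, and hence $J+\overline J$, which is excluded.

\emph{Step 2: an invariant algebra of functions.} We apply Theorem~\ref{thm:CG}
to $I$. Let $t$ be the list of the variables $t_1,\dots,t_r$ and of those of
$\fS$. It is not empty, since $I$ is infinite dimensional. We describe contact
fields by their Hamiltonians, and the other elements of $\fS$ by their
components. Then $I$ is a closed subspace of some $\C[[t]]^l$, with the following
properties.
\begin{enumerate}
\item[(a)] Each $h\in\fL$ acts on $I$ as the sum of a vector field $Z_h$ in the
variables $t$ and of a matrix with entries in $\C[[t]]$. The map $h\mapsto Z_h$
is a morphism of Lie algebras.
\item[(b)] For every $q\in\C[[t]]$ with $q(0)=0$, there is $f\neq0$ such that
$\C[[q]]f\subset I$. If $q$ is linear, one can take $f(0)\neq0$.
\end{enumerate}
Property (b) is clear if $I$ is a $\C[[t]]$-module, or if $q$ involves only
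$t_1,\dots,t_r$. In the remaining cases, take the Hamiltonian field of $q$ for
$H_k$, and a nonzero field $\partial_jq\,\partial_i-\partial_iq\,\partial_j$ for
$S_k$.

Let $\fL_0\subset\fL$ consist of the fields that vanish at $x$. We claim that
$Z_h(0)=0$ for $h\in\fL_0$. The elements of $I$ that vanish to a high order at
$x$ form an open $\fL_0$-invariant subspace, all of whose elements vanish at
$t=0$. With $q$ linear and $f$ as in (b), this subspace contains $q^jf$ for
large $j$. The value at $0$ of $(\ad h)^j(q^jf)$ is $j!\,(Z_hq(0))^jf(0)$, which
proves the claim.

By transitivity and the Poincar\'e--Birkhoff--Witt theorem, the map that sends
$u$ to the form $Y\mapsto(Yu)(x)$ identifies $\cO_x\otimes\C$ with the linear
forms on the enveloping algebra $U(\fL)$ that vanish on $\fL_0U(\fL)$. For
$q\in\C[[t]]$, the form $Y\mapsto(Yq)(0)$ has this property, by the claim. We
obtain a continuous $\fL$-equivariant morphism of algebras
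$\pi:\C[[t]]\to\cO_x\otimes\C$. Its image $\cY$ is closed and $\fL$-invariant,
hence graded. Some $Z_h(0)$ is nonzero, as otherwise $\{f\in I:f(0)=0\}$ would
be a proper nonzero closed ideal of $\fL$ in $I$. So some element of $\cY$ has a
nonzero differential at $x$.

Moreover, $\cY$ is the algebra of power series in a part of a coordinate system.
Indeed, choose $y_1,\dots,y_j\in\cY$ vanishing at $x$, whose differentials at
$x$ form a basis of $d\cY(x)$. The wedge products of $j+1$ elements of $d\cY$
span an $\fL$-invariant space of forms that vanish at $x$. By transitivity,
these forms are zero. Thus $\cY=\C[[y_1,\dots,y_j]]$.

\emph{Step 3: the functions $u_\phi$.} Choose $h_1,\dots,h_{2m}\in\fg_x$ whose
fields form a basis at $x$, and let $g(z)=\exp(\sum z_ih_i)$, with formal
parameters $z$. The map $u\mapsto(g(z)u)(x)$ identifies $\cO_x\otimes\C$ with
$\C[[z]]$. For $h\in\fg_x$ and $f\in I$, the function $\{h,f\}\in J$ is well
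defined, and corresponds to $\{g(z)h,g(z)f\}(x)$. By continuity, the differential
at $x$ of an element of $I$ depends only on a finite jet of this element at
$t=0$. By (a), $g(z)f$ is the product of a matrix with $f(g(z)t)$. The chain
rule now shows that $D(f)=\{h,f\}$ is a finite sum
\begin{equation}\label{eq:diffop}
D(f)=\sum_{i,\alpha}c_{i,\alpha}\,\pi(\partial^\alpha f_i),
\end{equation}
with coefficients $c_{i,\alpha}\in\cO_x\otimes\C$ independent of $f$. As $\pi$
is equivariant, the same holds when $D$ is an iterated bracket with elements of
$\fg_x$.

Let $p=\pi(q)$ with $q(0)=0$, and take $f$ as in (b). By transitivity, we can
choose $D$ with $D(f)(x)\neq0$. Then $u_\phi=D(\phi(q)f)$ has the
form~\eqref{eq:family} for all power series $\phi$, with $c_0(x)\neq0$.

\emph{Step 4: reality.} Assume that $I=\overline I$. We show that
$\cY=\overline\cY$. Let $p$ and $D$ be as in Step~3, and let $Y$ be a formal
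vector field that kills $\overline\cY$. By linear dependence over the field of
fractions, there is a nonzero operator $\sum_j\nu_jY^j$, with coefficients in
$\cO_x\otimes\C$, that kills the finitely many functions
$\overline{c_{i,\alpha}}$. Since $D(I)=\overline{D(I)}$, it kills $D(I)$
by~\eqref{eq:diffop}. Apply it to $u_\phi=e^{sp}\sum c_js^j$, where $\phi$ is an
exponential. The coefficient of the highest power of $s$ shows that $Yp=0$. As
$Y$ is arbitrary, the end of Step~2 gives $p\in\overline\cY$.

To conclude, choose $p\in\cY$ homogeneous with $dp(x)\neq0$, and real if
$I=\overline I$. Let $\lambda$ be its weight. Since $J$ is graded,
\eqref{eq:family} remains true when each $c_j$ is replaced by its component of
weight $j\lambda$, as one sees by taking monomials for $\phi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:osc}]
Suppose first that $\fg_x$ has an abelian ideal with a nonconstant element. Its
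closure is graded. By transitivity, it contains a homogeneous $p$ with
$dp(x)\neq0$. If there is no such ideal, take $p$ from Lemma~\ref{lem:family}.
In both cases the weight of $p$ is nonzero. Reversing the geodesic $x$ if
necessary, we assume that it is positive, so that $p$ is a nonconstant
polynomial on $L^+$. Since $\Gamma$ acts minimally on $\partial X$, we may also
assume that $\xi\in U$.

We claim that $\cW$ contains, for all real $s$, a function
\begin{equation}\label{eq:osc}
a\mapsto e^{is\,r(a)}R(a,s),
\end{equation}
where $r$ is a nonconstant real polynomial and $R$ is a nonzero polynomial. In
the abelian case, Lemma~\ref{lem:derivatives}(3) gives $e^{isp}\in\cW$. In the
situation of Lemma~\ref{lem:family} with $p$ real,
Lemma~\ref{lem:derivatives}(1) gives $u_\phi\in\cW$ for every polynomial $\phi$,
hence for every entire $\phi$. We take $\phi(z)=e^{isz}$. Finally, if $J$
commutes with $\overline J$, Lemma~\ref{lem:derivatives}(2) gives
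$u_\phi\overline{u_\psi}\in\cW$ for all entire $\phi$ and $\psi$. We choose
$\zeta\in\C$ such that $r=2\operatorname{Im}(\zeta p)$ is nonconstant on $L^+$,
and we take $\phi(z)=e^{s\zeta z}$ and $\psi(z)=e^{-s\zeta z}$. In each case
$R(0,0)\neq0$.

Let $R_0(a)s^j$ be the leading term of $R$ in $s$, and let $\sigma$ be the
Lebesgue measure $da$ on $B$. Multiply~\eqref{eq:osc} by
$s^{-j}\Theta(\xi,\cdot)$. As $s\to+\infty$, we get a bounded family in
$\cH(U,C)$, equal to $e^{isr}R_0\,\Theta(\xi,\cdot)+O(1/s)$. It tends weakly to
$0$ in $L^2(B,\sigma)$ by the Riemann--Lebesgue lemma, since the image of
$\sigma$ under $r$ is absolutely continuous. Its norm has a positive limit,
because $B$ has nonempty interior. Hence the restriction operator is not
compact.
\end{proof}

\section{Rigidity in the finite dimensional case}\label{sec:finite}

The case left out by Proposition~\ref{prop:osc} is the subject of the next
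statement.

\begin{prop}\label{prop:finite}
Assume that, for every typical $x$, the algebra $\fg_x$ is finite dimensional
and its abelian ideals consist of constants. Then $M$ is locally symmetric.
\end{prop}

We will construct a smooth invariant connection on $N$, show that $N$ is a
finite cover of a coadjoint orbit, and deduce from the homotopy type of $N$ that
$E^+$ and $E^-$ are smooth.

\subsection{A regularity lemma}

\begin{lem}\label{lem:regular}
Consider a smooth linear lift of the geodesic flow to a vector bundle over $SM$,
and a measurable invariant section $\psi$, defined on an invariant set
$\mathcal G$ of full measure. Assume that, for each $w\in\mathcal G$, the
restrictions of $\psi$ to the strong stable and to the strong unstable leaf of
$w$ extend to smooth sections on these leaves. Then $\psi$ coincides almost
everywhere with a smooth section.
\end{lem}
\begin{proof}
We may assume that $\mathcal G$ has full measure in the leaves of its points.
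Let $N_r(w)$ be the $C^r$ norm of $\psi$ on the strong stable ball of radius $1$
around $w$. Fix $T$ such that $g_T$ contracts the strong stable leaves by a
factor at least $2$. Differentiating $r$ times the invariance relation, we get
for all large $r$
\begin{equation}\label{eq:LY}
N_r(w)\leq\tfrac14N_r(g_Tw)+C_rN_{r-1}(g_Tw).
\end{equation}

The weak unstable leaf of a point of $\mathcal G$ is dense. Given $\epsilon>0$,
it contains a compact piece $D$ that meets every strong stable ball of radius
$\epsilon$. The section $\psi$ is bounded on $D\cap\mathcal G$. By absolute
continuity, the strong stable leaf of almost every $w$ meets $D$ only at points
of $\mathcal G$. Hence $N_0\leq C_\epsilon+2\epsilon N_1$ almost everywhere. We
combine this with the interpolation inequality
$N_{r-1}\leq\eta N_r+C_\eta N_0$, choosing first $\eta$ and then $\epsilon$
small. Then~\eqref{eq:LY} becomes $N_r(w)\leq\frac12N_r(g_Tw)+C'_r$. Iteration
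and Poincar\'e recurrence give $N_r\leq2C'_r$ almost everywhere.

The same bounds hold along the unstable leaves. By the local product structure
and absolute continuity, $\psi$ satisfies a uniform Lipschitz estimate for
almost every pair of nearby points. It thus has a continuous version, which is
uniformly smooth along all weak stable and strong unstable leaves. By Journ\'e's
lemma~\cite{Jou}, a continuous function with this property is smooth.
\end{proof}

\subsection{An invariant connection}

We work under the assumptions of Proposition~\ref{prop:finite}. Let $x$ be
typical, let $\fg=\fg_x$, and let $\fh=\{h\in\fg:dh(x)=0\}$. Note that $\fh$
contains all elements of weight $0$.

Let $\fn$ be the largest nilpotent ideal of $\fg$. Its center is an abelian
ideal, so it is $\R$. Its nilpotency class is at most $2$: otherwise, the next
to last nonzero term of its lower central series would be an abelian ideal that
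is not central. Thus $\fn=\R\oplus V$ is a Heisenberg algebra, where
$V=\{h\in\fn:h(x)=0\}$ may be zero. It follows that $\fg=V\oplus\fl$, where
\[
\fl=\{h\in\fg:\{h,V\}\subset V\}
\]
is a subalgebra containing $\fh$. The quotient $\fl/\R=\fg/\fn$ is reductive.
Let $\fz\subset\fl$ be the preimage of its center. The functions in
$\{\mathbf e_x,\fz\}$ are constant and vanish at $x$, so $\fz$ has weight $0$
and lies in $\fh$. For the same reason, $\{\fz,\fl\}=0$. Hence
$\fl=\fz\oplus\fs$, where $\fs=\{\fl,\fl\}$ is semisimple.

Let $F\in\fs$ represent the form $h\mapsto h(x)$ for the Killing form of $\fs$.
By transitivity, $\fh=\fz\oplus\ker(\ad F|_\fs)$. The part of weight $0$ of
$\fs$ is the centralizer of a semisimple element, so it contains a Cartan
subalgebra. This subalgebra commutes with $F$, hence $F$ is semisimple. Write
$F=F_h+F_e$ for its decomposition into hyperbolic and elliptic parts. The space
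\[
\fm=V\oplus\{F,\fs\}\simeq T_xN
\]
is an $\fh$-invariant complement of $\fh$, and its elements vanish at $x$. It
defines a formal $\fg$-invariant connection $\nabla$ at $x$, the canonical
connection of a reductive homogeneous space~\cite[Chapter~X]{KN}. All invariant
tensors are parallel for $\nabla$. This applies to its torsion, to its
curvature, to $\omega$, and to the invariant field of endomorphisms $Q$ whose
value at $x$ is $\ad F_h|_\fm$. These constructions involve no choices.

\begin{lem}\label{lem:connection}
There are a smooth $\Gamma$-invariant connection $\nabla$ and a smooth
$\Gamma$-invariant field $Q$ on $N$ whose Taylor series at almost every point
are the above. The torsion, the curvature, $\omega$ and $Q$ are parallel.
\end{lem}
\begin{proof}
Since $\fg$ is finite dimensional and graded, $\fg=\fg(L^+)=\fg_y$ for all
typical $y\in L^+$. The flows of its elements of negative weight act on the
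infinite jet of $N$ along $L^+$. They normalize $\fg$, and they are transitive
on $L^+$ by Proposition~\ref{prop:algebra}. So they carry the formal pair
$(\nabla,Q)$ at $x$ to the one at $y$. Hence the $k$-jet of this pair depends
smoothly on $y\in L^+$. As the pair is $\fg$-invariant, the derivative of its
$k$-jet along $L^+$ is the one prescribed by its $(k+1)$-jet. The same holds
along $L^-$.

The $k$-jets form a measurable invariant section of an affine bundle over $SM$,
which we embed in a vector bundle. By Lemma~\ref{lem:regular}, this section is
smooth. The compatibility between consecutive orders holds along $E^+\oplus E^-$
at almost every point, hence everywhere. So these sections are the jets of a
smooth pair. The last assertion follows by continuity.
\end{proof}

The connection has uniformly bounded coefficients in the charts at time $t$,
where a vector $u\in E_y^+$ has size $O(\theta^t)$. So $\exp_y(u)$ is defined.
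It lies at distance $O(\theta^t)$ from $y$ in these charts, hence in $L^+_y$.
The map $\exp_y$ sends a ball of $E_y^+$ of fixed size at time $t$
diffeomorphically onto a neighborhood of fixed size of $y$ in the plaque at time
$t$. Therefore
\begin{equation}\label{eq:exp}
\exp_y:E^\pm_y\to L^\pm_y\text{ is a diffeomorphism, for every }y\in N.
\end{equation}

\subsection{The developing map}

Fix a typical $x$ at which the Taylor series in Lemma~\ref{lem:connection} are
as stated. Let $Y\subset\fg^*$ be the connected coadjoint orbit of the form
$f:h\mapsto h(x)$, with its symplectic form. It is a reductive homogeneous
space, and its canonical connection is complete. The isomorphism
$T_xN=\fg/\fh=T_fY$ matches the torsions, the curvatures and the symplectic
forms. All these tensors are parallel, and $N$ is simply connected because
$m\geq2$. By~\cite[Chapter~VI, Sections 6 and~7]{KN}, this isomorphism is the
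differential of an affine symplectic local diffeomorphism $\dev:N\to Y$.

\begin{lem}\label{lem:cover}
The map $\dev$ is a finite covering.
\end{lem}
\begin{proof}
It suffices to show that it is proper as a map to $\fg^*$. For $u\in\fm$, define
$\psi(u)\in\fm$ by
\[
\omega(\psi(u),h)=\langle\exp(u)\cdot f,h\rangle
=\sum_{j\geq1}\frac{(-1)^j}{j!}\,f\bigl((\ad u)^jh\bigr),\qquad h\in\fm.
\]
Then $d\psi(0)=\pm\mathrm{Id}$. Up to sign, $f((\ad u)^jh)$ is the symplectic
product of $u$ with the component in $\fm$ of $(\ad u)^{j-1}h$. This component
is a universal expression in the torsion and the curvature. The same formula
therefore defines maps $\psi_y:T_yN\to T_yN$, smooth in $y\in N$ and
$\Gamma$-equivariant. The geodesics of $Y$ through $f$ are the curves
$\exp(su)\cdot f$. Hence $\psi_y(u)$ is a linear function of $\dev(\exp_yu)$,
with coefficients that are continuous in $y$.

Let $P_y$ be the Taylor polynomial of degree $k$ of $\psi_y^{-1}$ at $0$. For
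$u\in E^+_y$ and large $t$, the compactness of $SM$ gives
\[
\|P_y(\psi_y(u))-u\|_0\lesssim e^{ct}\|P_y(\psi_y(u))-u\|_t
\lesssim e^{ct}\|u\|_t^{k+1}\lesssim_u e^{ct}\theta^{(k+1)t}.
\]
If $k$ is large, we get $u=P_y(\psi_y(u))$. Let $y$ range over the compact set
of geodesics through $o$. By~\eqref{eq:exp}, every point of $N$ is of the form
$\exp_yu$ with $u\in E_y^+$. We have just seen that $u$ is bounded when
$\dev(\exp_yu)$ is.
\end{proof}

\begin{lem}\label{lem:split}
The bundle $TN$ is the direct sum of two parallel $\Gamma$-invariant subbundles,
both Lagrangian and integrable.
\end{lem}
\begin{proof}
Let $S$ be the adjoint group of $\fs$. The decomposition $\fg=V\oplus\fl$ shows
that $Y$ is diffeomorphic to $V\times(S\cdot F)$, where the adjoint orbit
$S\cdot F$ is embedded symplectically. Choose a Cartan involution of $\fs$ that
fixes $F_e$ and changes the sign of $F_h$, and let $\mathcal K$ be the
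corresponding maximal compact subgroup. The stabilizer of $F$ is invariant under
the involution. By a theorem of Mostow~\cite{Mos}, $S\cdot F$ is then a vector
bundle over the closed manifold $\mathcal K\cdot F$. By Lemma~\ref{lem:cover}, a
finite cover of this manifold has the homotopy type of $S^m$. Thus
$\dim\mathcal K\cdot F=m$.

The fiber of $\mathcal K\cdot F\to\mathcal K\cdot F_h$ is an adjoint orbit of
the stabilizer of $F_h$ in $\mathcal K$, namely the orbit of $F_e$. It is a
compact symplectic submanifold of $Y$, and so is its preimage in $N$. Since
$\omega$ is exact on $N$, it has dimension $0$. Hence
$m=\dim\mathcal K\cdot F_h=\dim\fs_+$, where $\fs_\pm$ are the sums of the
eigenspaces of $\ad F_h$ in $\fs$ with positive and negative eigenvalues.
Counting dimensions, we get $\fm=\fs_+\oplus\fs_-$. The spaces $\fs_\pm$ are
subalgebras, normalized by $\fh$, on which $f$ vanishes. So the positive and
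negative spectral subbundles of $Q$ have the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Let $D$ be one of the two subbundles of Lemma~\ref{lem:split}, and let
$D^\pm=D\cap E^\pm$. By Oseledets' theorem, $D=D^+\oplus D^-$ almost everywhere.
The dimensions of $D^\pm$ are upper semicontinuous. So this splitting holds
everywhere, and $D^\pm$ are continuous subbundles. We show that one of them is
zero. Assume that this is not the case.

The leaves of $D$ are totally geodesic. Inside such a leaf, the discs
$\exp_y(D_y^+)\subset L^+_y$ and $\exp_y(D_y^-)\subset L_y^-$ are transverse,
have complementary dimensions, and depend continuously on $y$. Consider a small
quadrilateral with stable and unstable sides. If two adjacent sides follow these
discs, then so do the other two. The quadrilateral then lies in a Lagrangian
plaque, and its area is zero.

Fix $y=(\xi_0,\eta_0)$. Let $(\xi_s,\eta_0)$, $0\leq s\leq1$, be a nonconstant
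geodesic segment of $\nabla$ starting from $y$ in a direction of $D^-$. Let
$(\xi_0,\eta_t)$, $t\geq0$, be a geodesic ray starting from $y$ in a direction
of $D^+$. By~\eqref{eq:exp}, $\eta_t\to\xi_0$ as $t\to\infty$. Let
$t_0\in(0,\infty]$ be the first time at which $\eta_t$ reaches the arc
$\{\xi_s\}$, and let $\xi$ be the point that it reaches. Let $\xi'$ be another
point of the arc. For $t_1<t_0$, we cut the rectangle
$\{(\xi_s,\eta_t):s\leq1,\ t\leq t_1\}$ into small quadrilaterals. By induction,
they all have zero area. By~\eqref{eq:area}, the difference
$(\xi|\eta_t)-(\xi'|\eta_t)$ is then constant for $t<t_0$. But it tends to
$+\infty$ as $t\to t_0$, a contradiction.

The two subbundles of Lemma~\ref{lem:split} are therefore $E^+$ and $E^-$, and
the Anosov splitting of the geodesic flow is $C^\infty$. A closed negatively
curved manifold with this property is locally symmetric, by the theorems of
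Benoist, Foulon and Labourie~\cite{BFL} and of Besson, Courtois and
Gallot~\cite{BCG} (see~\cite{Ruan} for the Cayley plane).
\end{proof}

\subsection{Symmetric spaces}

\begin{proof}[Proof of Theorem~\ref{thm:noncompact}]
By Propositions~\ref{prop:osc} and~\ref{prop:finite}, we may assume that $X$ is
a symmetric space of rank one, normalized to have maximal curvature $-1$. We
show that $\cH(U,C)$ then contains all continuous functions on $C$. The theorem
follows, with $\sigma$ the Lebesgue measure.

Choose horospherical coordinates $(\xi,y)$ on $X$, with $y>0$, whose point at
infinity lies in $U$. The Laplacian is
$(y\partial_y)^2-v\,y\partial_y+y^2\Delta_1+y^4\Delta_2$, where $\Delta_1$ and
$\Delta_2$ are differential operators in $\xi$. The Poisson kernel
$e^{-v(d(o,z)-2(z|\eta))}$, at $z=(\xi,y)$, has the form $y^vk(\xi,y^2,\eta)$.
The function $k$ is real analytic up to $y=0$ for $\xi\neq\eta$, and
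$k(\xi,0,\eta)$ is the product of $\Theta(\xi,\eta)$ with a positive function of
$\xi$.

Let $\nu$ be a measure on $C$ that annihilates $\cH(U,C)$. Near a finite point
of $U$, its Poisson integral is a convergent series
$\sum_{j\geq0}y^{v+2j}u_j(\xi)$ with $u_0=0$. Since this function is harmonic,
\[
2j(v+2j)u_j=-\Delta_1u_{j-1}-\Delta_2u_{j-2}\qquad(j\geq1,\ u_{-1}=0).
\]
All the $u_j$ are thus zero. The Poisson integral vanishes on an open set, hence
everywhere, and $\nu=0$.
\end{proof}

\begin{thebibliography}{BLPS99}

\bibitem[Anc88]{Anc} A.~Ancona, \emph{Positive harmonic functions and
hyperbolicity}, Potential theory, surveys and problems, Lecture Notes in Math.
1344, Springer, 1988.

\bibitem[BCG95]{BCG} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et
rigidit\'es des espaces localement sym\'etriques de courbure strictement
n\'egative}, Geom. Funct. Anal. \textbf{5} (1995).

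\bibitem[BDK01]{BDK} B.~Bakalov, A.~D'Andrea and V.~Kac, \emph{Theory of finite
pseudoalgebras}, Adv. Math. \textbf{162} (2001).

\bibitem[B\'en26]{Ben} T.~B\'enard, \emph{Proof of the singularity conjecture
for discrete subgroups of $\mathrm{SL}_2(\R)$}, arXiv:2609.17506.

\bibitem[BFL92]{BFL} Y.~Benoist, P.~Foulon and F.~Labourie, \emph{Flots d'Anosov
\`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc.
\textbf{5} (1992).

\bibitem[BHM11]{BHM} S.~Blach\`ere, P.~Ha\"issinsky and P.~Mathieu,
\emph{Harmonic measures versus quasiconformal measures for hyperbolic groups},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem[BLPS99]{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm,
\emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. \textbf{9}
(1999).

\bibitem[Bog26]{Bog} N.~Bogachev, \emph{Singularity of harmonic measures for
hyperbolic lattices}, arXiv:2609.40357.

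\bibitem[Coo93]{Coo} M.~Coornaert, \emph{Mesures de Patterson--Sullivan sur le
bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. \textbf{159}
(1993).

\bibitem[Fox26]{Fox} D.~J.~F.~Fox, \emph{Harmonic Hilbert rigidity of negatively
curved manifolds}, arXiv:2612.35450.

\bibitem[Gir17]{Gir} A.~Giralt, \emph{Cubulation of Gromov--Thurston manifolds},
Groups Geom. Dyn. \textbf{11} (2017).

\bibitem[GL93]{GL} Y.~Guivarc'h and Y.~Le~Jan, \emph{Asymptotic winding of the
geodesic flow on modular surfaces and continuous fractions}, Ann. Sci. \'Ec.
Norm. Sup\'er. \textbf{26} (1993).

\bibitem[GMM15]{GMM} S.~Gou\"ezel, F.~Math\'eus and F.~Maucourant, \emph{Entropy
and drift in word hyperbolic groups}, arXiv:1501.05082.

\bibitem[GT20]{GT} I.~Gekhtman and G.~Tiozzo, \emph{Entropy and drift for Gibbs
measures on geometrically finite manifolds}, Trans. Amer. Math. Soc.
\textbf{373} (2020).

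\bibitem[Gui68]{Gui} V.~Guillemin, \emph{A Jordan--H\"older decomposition for a
certain class of infinite dimensional Lie algebras}, J. Differential Geom.
\textbf{2} (1968).

\bibitem[INO08]{INO} M.~Izumi, S.~Neshveyev and R.~Okayasu, \emph{The ratio set
of the harmonic measure of a random walk on a hyperbolic group}, Israel J. Math.
\textbf{163} (2008).

\bibitem[Jou88]{Jou} J.-L.~Journ\'e, \emph{A regularity lemma for functions of
several variables}, Rev. Mat. Iberoamericana \textbf{4} (1988).

\bibitem[KL11]{KL} V.~Kaimanovich and V.~Le~Prince, \emph{Matrix random products
with singular harmonic measure}, Geom. Dedicata \textbf{150} (2011).

\bibitem[KN]{KN} S.~Kobayashi and K.~Nomizu, \emph{Foundations of differential
geometry}, volumes I and II, Interscience, 1963 and 1969.

\bibitem[KS17]{KS} B.~Kalinin and V.~Sadovskaya, \emph{Normal forms for
non-uniform contractions}, J. Mod. Dyn. \textbf{11} (2017).

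\bibitem[KT26]{KT} P.~Kosenko and G.~Tiozzo, \emph{Singularity of harmonic
measure for finitely supported random walks}, arXiv:2609.19115.

\bibitem[LR24]{LR} J.-F.~Lafont and L.~Ruffoni, \emph{Special cubulation of
strict hyperbolization}, Invent. Math. \textbf{236} (2024).

\bibitem[Mos55]{Mos} G.~D.~Mostow, \emph{On covariant fiberings of Klein
spaces}, Amer. J. Math. \textbf{77} (1955).

\bibitem[Ont20]{Ont} P.~Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math.
Inst. Hautes \'Etudes Sci. \textbf{131} (2020).

\bibitem[Ope26]{OAI} OpenAI, \emph{Entropy equality and local symmetry in
negative curvature}, preprint, September 2026, github.com/openai/math.

\bibitem[Ota92]{Ota} J.-P.~Otal, \emph{Sur la g\'eom\'etrie symplectique de
l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev.
Mat. Iberoamericana \textbf{8} (1992).

\bibitem[RS98]{RS} G.~Robertson and T.~Steger, \emph{Negative definite kernels
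and a dynamical characterization of property (T) for countable groups}, Ergodic
Theory Dynam. Systems \textbf{18} (1998).

\bibitem[Rua24]{Ruan} Y.~Ruan, \emph{The Cayley hyperbolic space and volume
entropy rigidity}, Math. Z. \textbf{306} (2024).

\end{thebibliography}
\end{document}
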